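\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathcal R}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title{Uniqueness of Stokes waves of given amplitude on deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Stokes wave on deep water is uniquely determined by its wavelength and its amplitude, the height of its crests above the undisturbed level. There is no smallness assumption. The amplitude parametrizes the set of all Stokes waves as one analytic curve, which converges to the extreme wave, and the crests of the extreme wave are strictly higher than those of every other wave. The proof combines analytic continuation across the free surface with energy identities for a non-periodic solution of the linearized problem.
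\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We classify by their amplitude the Stokes waves on deep water, that is, the irrotational periodic travelling gravity waves that are symmetric and monotone from crest to trough. By the \emph{amplitude} we always mean the height of the crest above the mean water level. For each wavelength there is a number $a_*$ such that exactly one wave has amplitude $a$ if $0<a<a_*$, and no smooth wave does if $a\ge a_*$. The value $a_*$ is the amplitude of the extreme wave, whose crests are stagnation points with corners of $120^\circ$.

Waves of large amplitude are usually obtained by global bifurcation. In this way Keady and Norbury \cite{KN} found a continuum of Stokes waves. Toland \cite{T1} obtained the extreme wave as a limit, and its corner was established in \cite{AFT,P1}. Analytic bifurcation theory gives a continuous curve of solutions. This was done on deep water by Buffoni, Dancer and Toland \cite{BDT}, and for constant vorticity over a flat bed by Constantin, Strauss and V\u arv\u aruc\u a \cite{CSV}. These methods do not tell whether the curve branches, whether it contains all the waves, or whether the waves keep growing along it. In particular they do not show that the so-called wave of greatest height is the highest. We answer these three questions in the classical case of zero vorticity and infinite depth. See \cite{H,T2} for surveys.

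The closest uniqueness results we know are the computer-assisted theorems of Kobayashi. They concern Nekrasov's equation, for a bounded range of its parameter \cite{K1} and for the extreme wave \cite{K2}. That parameter measures the fluid speed $q_c$ at the crest, whereas the amplitude is given by
\[
2ga=c^2-q_c^2
\]
and involves also the wave speed $c$. The speed is badly behaved. Computations and formal asymptotics \cite{LH1,LHF} show that it passes a maximum and then oscillates infinitely often as $q_c\to0$, and for solitary waves it is a theorem that the speed does not determine the wave \cite{P2}. So it is not enough to show that $q_c$ is a good parameter. We have to prove, at every wave, that $c^2$ varies more slowly than $q_c^2$.

Section 2 contains the equations and the main results, Theorems \ref{main} and \ref{limit}. In Section 3 we continue the square of the surface speed into the fluid by an ordinary differential equation. This device, and its use to obtain integral representations, come from Plotnikov and Toland \cite{PT1,PT2}. We deduce from it a holomorphic multiplier with positive real part, and a lower bound for the speed at the trough.

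Section 4 is the heart of the paper. We use the multiplier in identities of Rellich type for the linearized problem, which are akin to the monotonicity formulas of \cite{CS,FLS}. The variation of $c$ enters the linearized equation as a forcing term. We remove it by adding the infinitesimal dilation of the wave. The result is no longer periodic, and its failure to be periodic produces a positive term on the trough line which controls the variation of $c$. Section 5 completes the proofs, and Section 6 lists what remains open. In particular, for the crest-to-trough height we prove monotonicity only near the two ends of the curve. A few elementary calculations are collected in Appendix A.

\section{The free-boundary problem}

A \emph{Stokes wave} of wavelength $L$ consists of a speed $c>0$, a profile $\eta$ and a stream function $\psi$, both of class $C^{2,\alpha}$ and $L$-periodic in $X$, with the following properties. The profile is even, has mean zero, and satisfies $\eta'<0$ on $(0,L/2)$. For some constant $Q$,
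\begin{equation}\label{fb}
\begin{aligned}
&\Delta\psi=0 &&\text{in } Y<\eta(X),\\
&\psi=0,\quad |\nabla\psi|^2+2gY=Q &&\text{on } Y=\eta(X),\\
&\nabla\psi\to(0,c) &&\text{as } Y\to-\infty .
\end{aligned}
\end{equation}
Its amplitude is $a=\eta(0)$, and its crest-to-trough height is $H=\eta(0)-\eta(L/2)$. We write $c\rho$ and $cr$ for the values of $|\nabla\psi|$ at the crest and at the trough.

\begin{theorem}[Global Uniqueness]\label{main}
Fix $g,L>0$. There is $a_*\in(0,\infty)$ such that there is exactly one Stokes wave of each amplitude $a\in(0,a_*)$, and none of amplitude $a\ge a_*$. The set of all Stokes waves is a real-analytic curve, on which both $a\in(0,a_*)$ and $\rho\in(0,1)$ are global analytic coordinates, and $da/d\rho<0$ everywhere.
\end{theorem}

\begin{theorem}[The Highest Wave]\label{limit}
As $a\uparrow a_*$, the whole curve converges to the extreme wave, whose amplitude is $a_*$. If $c_*$ is its speed, then as $\rho\to0$
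\[
c=c_*+O(\rho^{2.7}),\qquad g\frac{da}{d\rho}=-c_*^2\rho+O(\rho^{1.7}),\qquad g\frac{dH}{d\rho}=-c_*^2\rho+O(\rho^{1.7}).
\]
Moreover, $H$ has at most finitely many critical points on the curve.
\end{theorem}

The convergence means that the functions $q$ and $\theta$ defined below converge uniformly and in $L^2$, respectively.

\subsection{Reformulation via conformal mapping}

We scale so that $g=1$ and $L=2\pi$, and put $\nu=c^{-2}$. Let $z(\zeta)$ be the conformal map from the lower half-plane onto the fluid that sends $0$ to the crest and has $z-\zeta$ bounded and $2\pi$-periodic. Then $\psi=c\im\zeta$. The function $W=1/z'$ is holomorphic in the variable
\[
s=-e^{-i\zeta},\qquad |s|<1,
\]
and equals $1$ at $s=0$. On the real axis we write $W=qe^{i\theta}$. Thus $cq$ is the fluid speed on the surface, $\tan\theta=-\eta'$, and $q(0)=\rho$, $q(\pi)=r$.

Over one period of the surface, $\int q^2\,dX=\int W^2dz=\int W\,d\zeta=2\pi$. Since $\eta$ has mean zero, it follows that $Q=c^2$, and so
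\begin{equation}\label{amp}
a=\tfrac12c^2(1-\rho^2),\qquad H=\tfrac12c^2(r^2-\rho^2).
\end{equation}
Differentiating the Bernoulli condition gives
\begin{equation}\label{nek}
q^2q'=\nu\sin\theta,\qquad\text{where } 0<\theta<\pi/2\ \text{ on }(0,\pi).
\end{equation}
Since $\theta$ is conjugate to $\log q$, bootstrapping shows that $W$ is smooth up to the boundary. Conversely, a solution of \eqref{nek} with $\log q$ even, periodic and of mean zero defines a Stokes wave through $z'=1/W$.

The functions $\im W$, $-\im(1/W)$ and $(\log q)'$ have the same first sine coefficient. By \eqref{nek} this gives the following relations, of a kind found in \cite{LH2}:
\begin{equation}\label{first}
\int_0^\pi q^3q'\sin x\,dx=\int_0^\pi qq'\sin x\,dx=\nu\int_0^\pi \frac{q'}q\sin x\,dx .
\end{equation}
From $q\ge\rho$ and the Cauchy--Schwarz inequality we obtain
\begin{equation}\label{nu}
\rho^2\le\nu\le1 .
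\end{equation}

We work in the half-strip $\R=\{\zeta=x-it:\ 0<x<\pi,\ t>0\}$. Its sides are the \emph{crest line} $x=0$ and the \emph{trough line} $x=\pi$, on which $W$ is real and positive. By the maximum principle, $0<\arg W<\pi/2$ in $\R$. Since $\partial_t\log|W|=\partial_x\arg W$, the function $W$ is nondecreasing in $t$ on the crest line and nonincreasing on the trough line. Throughout the paper,
\[
S=\sin(x/2),\qquad C=\cos(x/2),\qquad \delta=1-\rho^2,\qquad j=1.45,\qquad \gamma=1-j/2=0.275 .
\]

\section{Analytic continuation and a priori bounds}

A \emph{Pick function} is a holomorphic function on the upper half-plane with nonnegative imaginary part. We use two standard consequences of the Nevanlinna representation \cite[Chapter 6]{SSV}.
\begin{itemize}
\item[(P1)] If a Pick function $f$ extends continuously to $(0,\infty)$ with nonnegative values, then $f(\xi)$ is nondecreasing and $f(\xi)/\xi$ is nonincreasing there.
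\item[(P2)] If a Pick function $f$ extends continuously to $(-1,\infty)$ with real values and $f(0)=0$, then $f(s)=\int_{[0,1]}s(1+\beta s)^{-1}d\sigma(\beta)$ for a finite measure $\sigma\ge0$.
\end{itemize}
We also use the maximum principle in $\R$ for harmonic functions of polynomial growth.

\begin{lemma}[Continuation]\label{cont}
The function $q^2$ extends to a function $E=R-iJ$ that is holomorphic in $\R$ and continuous on $\overline\R$, with $|E|=O(1+t)$ and $R,J>0$ in $\R$. On the trough line $E$ is real and positive. On the crest line,
\begin{equation}\label{par}
J^2\le3W^2R .
\end{equation}
\end{lemma}

\begin{proof}
For $x\in(0,\pi)$ we solve
\begin{equation}\label{ode}
E_t=\nu\Big(\frac1W-\frac WE\Big),\qquad E|_{t=0}=q(x)^2 .
\end{equation}
Then $(E^2)_t=2\nu(E/W-W)$. While $E$ lies in the closed fourth quadrant, we have $\im(E/W)\le0$ and $\im W>0$, so $\im E^2$ decreases strictly from $0$. Hence $E$ enters the open fourth quadrant, stays there, and does not approach $0$. As $W$ and $1/W$ are bounded, the solution is global and $|E|=O(1+t)$ uniformly in $x$.

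The quantity $D=E_x-iE_t$ satisfies $D_t=\nu WE^{-2}D$, and it vanishes at $t=0$ by \eqref{nek}. So $E$ is holomorphic. The derivative of $E^2$ is bounded on bounded subsets of $\R$. Therefore $E^2$ and $E$ extend continuously to $\overline\R$, and the equation for $E^2$ holds on both sides.

On the trough line \eqref{ode} is a real equation, and $(E-W^2)_t\ge\nu(E-W^2)/(WE)$. Thus $E\ge W^2$ there.

On the crest line the equation for $E^2$ gives $(RJ)_t=\nu J/W$. Where $J>0$ we also have $J_t=\nu WJ/|E|^2\le\nu W/J$. Since $W$ is nondecreasing,
\[
(3W^2RJ-J^3)_t\ge3\nu WJ-3\nu WJ=0
\]
on each maximal interval where $J>0$. At the left end of such an interval $J=0$, and \eqref{par} follows.
\end{proof}

\begin{lemma}[The Multiplier]\label{mult}
The function $m=\frac12(W+E/W)E^{j/2}$ equals $q^{j+1}\cos\theta$ for $t=0$ and satisfies $\re m\ge0$ on $\overline\R$. On the trough line $m$ is real, $m\ge r^{j+1}$, and $m/\cosh(t/2)$ is nonincreasing. Furthermore,
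\begin{equation}\label{grow}
\frac{q'}q\le\frac C{4S}\quad\text{and}\quad q\ge rS^{1/2}\qquad\text{on }(0,\pi).
\end{equation}
\end{lemma}

\begin{proof}
On the crest line put $u=J/W^2$. If $u=0$ then $m\ge0$. Otherwise, \eqref{par} and \eqref{A1} give
\[
0\le-\arg m\le\arctan\frac{3u}{3+u^2}+\frac j2\arctan\frac3u<\frac\pi2 .
\]
On the rest of $\partial\R$ we have $m>0$. By the maximum principle, $m$ takes its values in the closed fourth quadrant, as does $E$.

The map $\xi=\sin^2(\zeta/2)$ takes $\R$ onto the lower half-plane. It equals $S^2\in(0,1)$ on the top of $\R$, and $\cosh^2(t/2)\ge1$ on the trough line. After reflection, $m^2$ and $E^2$ are therefore Pick functions of $\xi$, positive on $(0,\infty)$. The remaining claims follow from (P1).
\end{proof}

\begin{lemma}[Representation]\label{rep}
Let $0<|p|\le2$ and $G_p=(W^p-1)/p$. There is a probability measure $\sigma_p$ on $(0,1]$ such that
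\begin{equation}\label{repr}
G_p(\zeta)=G_p(\pi)\int\frac{1-v}{1+bv}\,d\sigma_p(b),\qquad v=\frac{1-s}{1+s},\qquad \int\frac{d\sigma_p(b)}b=\frac{|G_p(0)|}{G_p(\pi)} .
\end{equation}
\end{lemma}

\begin{proof}
We have $\im(E/W)<0$ in $\R$. Also $\re(E/W)\ge0$ on $\partial\R$, and hence in $\R$. The formula $W(\bar\zeta)=\overline{E(\zeta)/W(\zeta)}$ thus continues $W$ to the whole strip $0<x<\pi$, without zeros and with $0<\arg W\le\pi/2$. This strip is the upper half of the $s$-plane, and $W$ is continuous and positive for $s\in(-1,\infty)$. We apply (P2) to $G_p$ and substitute $b=(1-\beta)/(1+\beta)$. The last identity follows by monotone convergence as $s\downarrow-1$, and it shows that there is no mass at $b=0$.
\end{proof}

On the trough line $v=\tanh(t/2)$. On the real axis $v=-iC/S$, so that
\begin{equation}\label{imG}
\im G_p=G_p(\pi)\int\frac{(1+b)SC}{S^2+b^2C^2}\,d\sigma_p(b).
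\end{equation}

\begin{lemma}[Speed at the Trough]\label{trough}
Every Stokes wave satisfies $|W^2-1|\le\delta$ and
\begin{equation}\label{rlow}
\nu\,(r^2-1)^2\ge0.1078\,\delta^2(1+6\rho^2).
\end{equation}
\end{lemma}

\begin{proof}
The kernel in \eqref{repr} has modulus at most $1/b$, and at $x=\pi/2$ its real part is nonnegative. Taking $p=2$ we obtain $|W^2-1|\le\delta$ and $q(\pi/2)\ge1$. So $q(x_1)=1$ for some $x_1\le\pi/2$. By \eqref{first},
\begin{equation}\label{bal}
\int_0^{x_1}(1-q^2)(q^2)'\sin x\,dx=\int_{x_1}^\pi(q^2-1)(q^2)'\sin x\,dx .
\end{equation}
We bound the left side from below and the right side from above.

On $[0,x_1]$ write $1-q^2=\delta\cos\varphi$ with $0\le\varphi\le\pi/2$. Since $|W^2-1|^2=(1-q^2)^2+4q^2\sin^2\theta$, we have $2q\sin\theta\le\delta\sin\varphi$. Then \eqref{nek} gives $(1-\delta\cos\varphi)\varphi'\le\nu$, whence
\[
x\ge x_0(\varphi):=(\varphi-\delta\sin\varphi)/\nu .
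\]
The function $x_0$ is convex, with $x_0(0)=0$ and $x_0(\pi/2)\le x_1\le\pi/2$. Hence $x_0\le\varphi$, and $\sin x\ge\sin x_0\ge x_0\sin\varphi/\varphi$. By \eqref{A2}, the left side of \eqref{bal} is at least
\[
\frac{\delta^2}{2\nu}\int_0^{\pi/2}\sin2\varphi\,\frac{\sin\varphi}\varphi\,(\varphi-\delta\sin\varphi)\,d\varphi\ \ge\ \frac{\delta^2}{2\nu}\cdot0.09523\,(1+6\rho^2).
\]

On $[x_1,\pi]$ write $q^2-1=(r^2-1)y$ with $0\le y\le1$, and let $\ell=\log S^2$. We have $dq^2/d\ell=2\nu(S/C)\im G_{-1}$, which is nondecreasing in $x$ by \eqref{imG}. So $\ell$ is a concave function of $y$, with $\ell(1)=0$ and $\ell(0)\le-\log2$. Let $-\lambda(1-y)$ be the linear function that agrees with $\ell$ at $y=1$ and at the point where $\ell=-\log2$. By concavity it lies between $\ell(y)$ and $-\log2$ for every $y$. Now $\sin^2x=4(e^\ell-e^{2\ell})$ decreases as $\ell$ moves away from $-\log2$. The Cauchy--Schwarz inequality and \eqref{A3} therefore give
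\[
\Big(\int_0^12y\sin x\,dy\Big)^2\le4\int_0^12y\big(e^{-\lambda(1-y)}-e^{-2\lambda(1-y)}\big)dy\le0.78<0.8832^2 .
\]
So the right side of \eqref{bal} is at most $0.8832\,(r^2-1)^2/2$. Since $0.09523/0.8832>0.1078$, we obtain \eqref{rlow}.
\end{proof}

\section{The linearized problem}

Let $\Pi=\Pi_1+i\Pi_2$ and $\kappa$ denote variations of $\log W$ and $\log c$. Thus $\Pi$ is holomorphic in $|s|<1$, real on the real diameter and zero at $s=0$, and its boundary values are in $H^1$. The linearization of \eqref{nek} is
\begin{equation}\label{lin}
(q^3\Pi_1)'=\nu\,\Pi_2\cos\theta-2\kappa\nu\sin\theta .
\end{equation}
The value $\Pi(0)$ at the crest is the variation of $\log\rho$.

\begin{theorem}[Variation of the Speed]\label{key}
Let $(\Pi,\kappa)\ne(0,0)$ solve \eqref{lin} at a Stokes wave. Then $\Pi(0)\ne0$, and
\begin{equation}\label{keyineq}
\delta\,|\kappa|<\rho^2|\Pi(0)|,\qquad \delta^2\kappa^2\le8\rho^{j+4}\Pi(0)^2 .
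\end{equation}
\end{theorem}

\subsection{An energy identity}

The infinitesimal dilation $\Sigma=\zeta W'/W$ equals $xq'/q+ix\theta'$ on the real axis. By \eqref{nek}, $(q^3\Sigma_1)'=\nu\Sigma_2\cos\theta+\nu\sin\theta$. For a real number $\varepsilon$ we put
\[
P=P_1+iP_2=\Pi+2\varepsilon\kappa\Sigma,\qquad N=q^3P_1 .
\]
Then
\begin{equation}\label{Neq}
N'=\nu P_2\cos\theta-2(1-\varepsilon)\kappa\nu\sin\theta,\qquad N(0)=\rho^3\Pi(0),\quad N(\pi)=r^3\Pi(\pi).
\end{equation}
On the crest line $P$ is real. On the trough line, with $\chi=-\partial_t\log W\ge0$,
\begin{equation}\label{Ptr}
P=\Pi-2\varepsilon\kappa t\chi-2\pi i\varepsilon\kappa\chi .
\end{equation}

Let $h$ be one of the functions $1$, $\sin^2(\zeta/2)$, $\cos(\zeta/2)$, and put $\mu=hq^{j-2}$ on $[0,\pi]$. Since $P=O(te^{-t})$, the function $hmP^2$ decays exponentially in $\R$. On the top of $\R$ we have $\im(hmP^2)=2\mu NP_2\cos\theta$. Cauchy's theorem and \eqref{Neq} now give
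\begin{multline}\label{en}
\big[\mu N^2\big]_0^\pi-\int_0^\pi\mu'N^2\,dx+4(1-\varepsilon)\kappa\nu\int_0^\pi\mu N\sin\theta\,dx\\
=\nu\int_0^\infty\re(hmP^2)\big|_{x=\pi}\,dt-\nu\int_0^\infty\re(hmP^2)\big|_{x=0}\,dt .
\end{multline}
In the rest of this section, integrals in $t$ are taken along the trough line.

\subsection{Proof of Theorem \ref{key}}

\emph{Step 1: two choices in the energy identity.} Let $T=r^{j+4}\Pi(\pi)^2$. We first take $h=1$ and $\varepsilon=1$. Since $\re m\ge0$ on the crest line, \eqref{en} and \eqref{Ptr} yield
\begin{equation}\label{I}
T+\mathcal D+\nu\int m\big\{4\pi^2\kappa^2\chi^2-(\Pi-2\kappa t\chi)^2\big\}dt\le\rho^{j+4}\Pi(0)^2,
\end{equation}
where $\mathcal D=(2-j)\int_0^\pi q^{j-3}q'N^2dx\ge0$.

To control the negative term in \eqref{I} we take $h=\sin^2(\zeta/2)$ and $\varepsilon=0.3$. Now $h=-\sinh^2(t/2)\le0$ on the crest line, and $h=\cosh^2(t/2)$ on the trough line. By \eqref{grow},
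\[
\frac{\mu'}\mu=\frac CS-(2-j)\frac{q'}q\ge0.8625\,\frac CS .
\]
Completing the square in $N$ in \eqref{en}, we find
\begin{equation}\label{II}
\nu\int m\cosh^2\frac t2\,\big\{(\Pi-2\varepsilon\kappa t\chi)^2-4\pi^2\varepsilon^2\kappa^2\chi^2\big\}dt\le T+\frac{4(1-\varepsilon)^2\kappa^2\nu^2}{0.8625}\,\mathcal I,
\end{equation}
where
\[
\mathcal I=\int_0^\pi\frac{S^3}C\,q^{j-2}\sin^2\theta\,dx .
\]
For real $\Pi,A,B$ we have $\cosh^2(t/2)(\Pi-A)^2-(\Pi-B)^2\ge-(A-B)^2\coth^2(t/2)$. When \eqref{I} and \eqref{II} are added, $T$ cancels and this inequality eliminates $\Pi$. We are left with
\begin{equation}\label{sum}
\mathcal Q\,\kappa^2+\mathcal D\le\rho^{j+4}\Pi(0)^2,
\end{equation}
where
\[
\mathcal Q=4\nu\int m\chi^2w\,dt-\frac{1.96}{0.8625}\,\nu^2\mathcal I,\qquad
w=\pi^2\Big(1-0.09\cosh^2\frac t2\Big)-0.49\,t^2\coth^2\frac t2 .
\]
The number $\mathcal Q$ depends only on the wave. It remains to bound it from below.

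\emph{Step 2: reduction to $\rho$ and $r$.} We use Lemma \ref{rep} with $p=-\gamma$. Put $G=G_{-\gamma}$, $\sigma=\sigma_{-\gamma}$ and
\[
\Delta=G(\pi)=\frac{1-r^{-\gamma}}\gamma,\qquad \bar b=\Big(\int\frac{d\sigma}b\Big)^{-1}=\frac{1-r^{-\gamma}}{\rho^{-\gamma}-1}\in(0,1].
\]
On the real axis $\im G=q^{-\gamma}\sin(\gamma\theta)/\gamma\ge q^{-\gamma}\sin\theta$, and $2\gamma=2-j$. So \eqref{imG}, Jensen's inequality and \eqref{A4} give
\begin{equation}\label{Ib}
\mathcal I\le\tfrac43\Delta^2 .
\end{equation}

On the trough line,
\[
\chi\cosh^2\frac t2=-W^\gamma G_t\cosh^2\frac t2=\frac\Delta2\,W^\gamma\int\frac{1+b}{(1+bv)^2}\,d\sigma(b)
\]
is nonincreasing in $t$. By Lemma \ref{mult}, so is $m\chi^2\cosh^3(t/2)$. The function $w$ is also decreasing. Chebyshev's inequality for two monotone functions, with respect to the measure $\sech^3(t/2)\,dt$, together with \eqref{A5}, gives the first inequality in
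\begin{equation}\label{cheb}
\int m\chi^2w\,dt\ge5.45\int m\chi^2dt\ge5.45\,r^{j+1}\int G_t^2\,dt .
\end{equation}
The second holds because $m\ge r^{j+1}$ and $W\ge1$.

For $0\le v\le1$ the kernel in \eqref{repr} is a concave function of $1/b$. Hence $G\le\bar G:=\Delta(1-v)/(1+\bar bv)$ on the trough line, with equality at $t=0$. Since $\bar G$ is convex in $t$, integration by parts gives $\int(G_t-\bar G_t)\bar G_t\,dt\ge0$. Consequently
\begin{equation}\label{Gt}
\int G_t^2\,dt\ge\int\bar G_t^2\,dt=\frac{2+\bar b}6\,\Delta^2 .
\end{equation}

Combining \eqref{Ib}--\eqref{Gt} and using $\nu\le1$, we obtain
\[
\mathcal Q\ge\nu\,r^{j+1}\Delta^2\,\mathcal N,\qquad \mathcal N:=3.633\,(2+\bar b)-3.03\,r^{-2.45}>0 .
\]
Write $r=e^u$. Then $u\le\frac12\log2$ by Lemma \ref{trough}, and $\Delta\ge ue^{-\gamma u/2}$. Therefore
\[
r^{j+1}\Delta^2\ge u^2e^{2.175u}\ge u^2e^{2u+u^2/3}\ge e^{2u}\sinh^2u=\tfrac14(r^2-1)^2 .
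\]
By \eqref{rlow}, it follows that
\begin{equation}\label{Qlow}
\mathcal Q\ge0.02695\,\delta^2(1+6\rho^2)\,\mathcal N .
\end{equation}

\emph{Step 3: the constants.} We claim that
\begin{equation}\label{claim}
\mathcal N>\mathcal N_0(\rho):=\frac{\rho^j}{0.02695\,(1+6\rho^2)} .
\end{equation}
The function $\mathcal N_0$ increases up to $\rho^2=29/66$, where it is less than $5.63$, and then decreases. Also $\mathcal N_0(0.4)<5.02$. By \eqref{rlow} and \eqref{nu},
\[
r^2-1\ge(1-\rho^2)\sqrt{0.1078\,(1+6\rho^2)} .
\]
The right side is log-concave in $\rho^2$, so its minimum over an interval is attained at an endpoint. Since $\bar b$ increases with both $r$ and $\rho$, we get the first three rows of the following table.
\[
\begin{array}{c|c|c|c|c}
\rho & r^2\ge & \bar b\ge & \mathcal N\ge & \mathcal N_0<\\ \hline
(0,\,0.4] & 1.328 & 0 & 5.12 & 5.02\\
{[0.4,\,0.6]} & 1.373 & 0.148 & 5.74 & 5.63\\
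{[0.6,\,0.8]} & 1.26 & 0.207 & 5.73 & 5.63\\
{[0.8,\,1)} & 1 & 0.49 & 6.01 & 5.63
\end{array}
\]
In the last row $\delta\le0.36$ and $r^2\ge1+0.722\,\delta$, so that
\[
\bar b\ge\frac{1-(1+0.722\,\delta)^{-\gamma/2}}{(1-\delta)^{-\gamma/2}-1}.
\]
The numerator is concave in $\delta$, the denominator is convex, and both vanish at $\delta=0$. The quotient is thus smallest at $\delta=0.36$, where it exceeds $0.49$. This proves \eqref{claim}.

By \eqref{Qlow}, \eqref{claim} and the table, $\mathcal Q>\rho^j\delta^2$ and $\mathcal Q\ge\delta^2/8$. If $\Pi(0)=0$, then \eqref{sum} gives $\kappa=0$ and $\mathcal D=0$. Hence $\Pi_1=0$ on the real axis and $\Pi=0$, which is excluded. So $\Pi(0)\ne0$, and \eqref{keyineq} follows from \eqref{sum}. \qed

\section{The global curve}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal X$ be the space of even $2\pi$-periodic $H^1$ functions of mean zero, and $\mathcal Y$ the space of odd $2\pi$-periodic $L^2$ functions. For $\tau\in\mathcal X$ let $\theta=\mathcal C\tau$, where $\mathcal C\cos nx=-\sin nx$. The map
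\[
\mathcal F:\mathcal X\times(0,\infty)\to\mathcal Y,\qquad \mathcal F(\tau,\nu)=\tau'-\nu e^{-3\tau}\sin\mathcal C\tau,
\]
is real-analytic. Through $\tau=\log q$, the Stokes waves form the set $\K$ of zeros of $\mathcal F$ with $0<\theta<\pi/2$ on $(0,\pi)$.

By \eqref{imG} with $p=1$, each of them satisfies $q\sin\theta\ge(r-1)SC$. By bootstrapping, zeros of $\mathcal F$ that are close in $H^1$ are close in every $C^k$. Hence $\K$ is open in the zero set of $\mathcal F$.

The operator $\partial_\tau\mathcal F$ is a compact perturbation of the isomorphism $\partial_x:\mathcal X\to\mathcal Y$. So $D\mathcal F$ is Fredholm of index one. Its kernel at a point of $\K$ corresponds to the solutions of \eqref{lin}, and by Theorem \ref{key} the functional $\Pi(0)$ is injective on that kernel. Thus the kernel is one-dimensional and $D\mathcal F$ is onto. It follows that $\K$ is an analytic one-dimensional manifold, and that $\rho:\K\to(0,1)$ is a local diffeomorphism.

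This map is also proper. Indeed, let $\rho$ range over a compact subset of $(0,1)$. By \eqref{nu}, $\nu$ stays in a compact subset of $(0,\infty)$. By \eqref{nek}, $\tau$ is bounded in $H^1$, and then in $H^2$. Any limit point is a nontrivial zero of $\mathcal F$, and it has $0\le\theta\le\pi/4$ on $[0,\pi]$ by Lemma \ref{trough}. If $\theta$ vanished at a point of $(0,\pi)$, Hopf's lemma and the Cauchy--Riemann equations would give $\tau'<0$ there, contradicting the equation. So the limit lies in $\K$.

Consequently $\rho$ maps each component of $\K$ diffeomorphically onto $(0,1)$. As $\rho\to1$, \eqref{nu}, Lemma \ref{trough} and \eqref{nek} show that $(\tau,\nu)\to(0,1)$ in $\mathcal X\times\mathbb R$. Since $\partial_\tau\mathcal F(0,\nu)\cos nx=(\nu-n)\sin nx$, the Crandall--Rabinowitz theorem \cite{CR} applies at this point. It says that the nontrivial zeros nearby form one analytic curve
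\begin{equation}\label{loc}
\tau=-\epsilon\cos x+O(\epsilon^2),\qquad \nu=1+O(\epsilon),\qquad 0<|\epsilon|<\epsilon_0 .
\end{equation}
Exactly the half $\epsilon>0$ lies in $\K$. Hence $\K$ is nonempty and has only one component, and $\rho$ is a global coordinate on it.

Now take $\Pi=\rho\,\partial_\rho\log W$ and $\kappa=\rho\,\partial_\rho\log c$ along $\K$, so that $\Pi(0)=1$. By \eqref{amp} and \eqref{keyineq},
\begin{equation}\label{da}
\rho\,\frac{da}{d\rho}=c^2(\delta\kappa-\rho^2)<0 .
\end{equation}
As $\rho\to1$ we have $a\to0$. As $\rho\to0$, \eqref{keyineq} gives $\kappa=O(\rho^{2.725})$. So $c$ has a finite positive limit $c_*$, and $a\to a_*:=c_*^2/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
We keep the same $\Pi$ and $\kappa$, and let $\rho\le1/2$. The estimates for $c$ and $da/d\rho$ follow from $\kappa=O(\rho^{2.725})$ and \eqref{da}.

Apply \eqref{en} with $h=\cos(\zeta/2)$ and $\varepsilon=0$. Now $h$ is positive on the crest line and purely imaginary on the trough line, where $m$ and $\Pi$ are real. With $\mu=Cq^{j-2}$ and $N=q^3\Pi_1$ we obtain
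\[
\frac12\int_0^\pi Sq^{j-2}N^2dx+\int_0^\pi\mu\,\frac{q'}q\big\{(2-j)N^2+4\kappa q^3N\big\}dx\le\rho^{j+4}.
\]
The expression in braces is at least $-4\kappa^2q^6/(2-j)$, and $q\le\sqrt2$. So the first integral is $O(\rho^{j+4})$. By \eqref{grow} we have $Sq^{j+4}\ge S^4$, and therefore $\|S^2\Pi_1\|_{L^2}=O(\rho^{2.725})$.

The function $\sin^2(\zeta/2)\,\Pi=(1+s)^2\Pi/(4s)$ is holomorphic in the unit disc and real at its centre. By Parseval's identity, the $L^2$ norm of its imaginary part is at most that of its real part. Thus
\begin{equation}\label{L2}
\|S^2\Pi\|_{L^2}=O(\rho^{2.725}).
\end{equation}
Integrating \eqref{L2} against $d\rho/\rho$ shows that $\log W$ converges in $L^2_{\rm loc}(0,2\pi)$ as $\rho\to0$. Since $\theta$ is bounded and $|(q^3)'|\le3$, we conclude that $\theta$ converges in $L^2$ and $q$ converges uniformly.

By \cite{T1,AFT,P1}, some sequence of Stokes waves with $\rho\to0$ converges to the extreme wave, with a stagnation point and a corner of $120^\circ$ at each crest. That wave is therefore the limit of the whole curve. Its elevation is the uniform limit of $\frac12c^2(1-q^2)$, so its amplitude is $a_*$.

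By \eqref{L2} and \eqref{lin}, the norm of $q^3\Pi_1$ in $H^1(\pi/2,\pi)$ is $O(\rho^{2.725})$. Hence $\Pi(\pi)=O(\rho^{2.725})$, and \eqref{amp} gives
\[
\rho\,\frac{dH}{d\rho}=c^2\big\{(r^2-\rho^2)\kappa+r^2\Pi(\pi)-\rho^2\big\}=-c_*^2\rho^2+O(\rho^{2.725}).
\]
At the other end of the curve, \eqref{loc} gives $H=2\epsilon+O(\epsilon^2)$, analytically in $\epsilon$. So the analytic function $dH/d\rho$ does not vanish near $\rho=0$ or $\rho=1$, and it has finitely many zeros.
\end{proof}

\section{Further questions and conjectures}

Computations indicate that the crest-to-trough height $H$ has no critical points at all. Theorem \ref{limit} leaves open finitely many of them, in a compact part of the curve. To remove them one would need a good explicit bound for $\Pi(\pi)$, the term which cancels when \eqref{I} and \eqref{II} are added.

We conjecture that Theorem \ref{main} holds for irrotational periodic waves of every finite depth. The continuation argument of Lemma \ref{cont} applies over a flat bed, but the dilation $\Sigma$ is not real on the bed, and the constants in Section 4 would depend on the depth.

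For the rotational waves of \cite{CSV}, such a result can be expected only under a restriction on the vorticity. With strong adverse vorticity the computed curves fold back in height \cite{SS}, and they can contain overhanging waves \cite{CH}.

\appendix
\section{Some elementary estimates}

\emph{(i)} For $u>0$,
\begin{equation}\label{A1}
\arctan\frac{3u}{3+u^2}+0.725\arctan\frac3u<\frac\pi2 .
\end{equation}
The derivative of the left side has the sign of $20.475-16.875u^2-1.725u^4$. So the maximum is attained at $u=1.0447\ldots$, where the two arctangents are less than $37.46^\circ$ and $70.81^\circ$. The left side is then less than $88.8^\circ$.

\emph{(ii)} We have $\int_0^{\pi/2}\sin2\varphi\sin\varphi\,d\varphi=2/3$. In terms of the sine integral,
\[
\int_0^{\pi/2}\frac{\sin2\varphi\sin^2\varphi}\varphi\,d\varphi=\tfrac12\operatorname{Si}(\pi)-\tfrac14\operatorname{Si}(2\pi)=0.571430\ldots
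\]
Since $\delta=1-\rho^2$, it follows that
\begin{equation}\label{A2}
\int_0^{\pi/2}\sin2\varphi\,\frac{\sin\varphi}\varphi\,(\varphi-\delta\sin\varphi)\,d\varphi\ge0.09523\,(1+6\rho^2).
\end{equation}

\emph{(iii)} For $\lambda>0$ and $B=1-e^{-\lambda}$,
\begin{equation}\label{A3}
\int_0^12y\big(e^{-\lambda(1-y)}-e^{-2\lambda(1-y)}\big)dy=\frac{\lambda-B-B^2/2}{\lambda^2}\le0.195 .
\end{equation}
Indeed, $f(\lambda)=0.195\lambda^2-\lambda+B+B^2/2$ satisfies $f(0)=0$ and $f'=0.39\lambda-B^2$. The function $B^2/\lambda$ increases and then decreases, and $f'(1.7)<0<f'(1.8)$. So $f$ has a single local minimum on $(0,\infty)$, and it lies in $(1.7,1.8)$. On that interval $|f'|<0.05$, while $f(1.7)>0.014$. Hence $f\ge0$.

\emph{(iv)} For $b=e^{-u}\in(0,1)$, taking $S^2$ as the variable of integration gives
\begin{equation}\label{A4}
\int_0^\pi\frac{S^3}C\Big(\frac{(1+b)SC}{S^2+b^2C^2}\Big)^2dx=\frac{\sinh2u-2u}{2\sinh u\,(\cosh u-1)}\le\frac43 .
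\end{equation}
The inequality is equivalent to $8\sinh u\le\sinh2u+6u$, which holds term by term in the Taylor series. For $b=1$ the integral equals $4/3$.

\emph{(v)} With all integrals over $(0,\infty)$, we have $\int\sech^3(t/2)\,dt=\pi/2$ and $\int\sech(t/2)\,dt=\pi$. Also
\[
\int t^2\coth^2\frac t2\,\sech^3\frac t2\,dt=8\int u^2\Big(\frac{\cosh u}{\sinh^2u}-\frac1{\cosh u}\Big)du=4\pi^2-\pi^3 .
\]
Hence the function $w$ of Section 4 satisfies
\begin{equation}\label{A5}
\frac{\int w\sech^3(t/2)\,dt}{\int\sech^3(t/2)\,dt}=0.82\,\pi^2-0.49\,(8\pi-2\pi^2)=5.4502\ldots
\end{equation}

\begin{thebibliography}{99}

\bibitem{AFT} C. J. Amick, L. E. Fraenkel and J. F. Toland, On the Stokes conjecture for the wave of extreme form, \emph{Acta Math.} 148 (1982), 193--214.

\bibitem{BDT} B. Buffoni, E. N. Dancer and J. F. Toland, The sub-harmonic bifurcation of Stokes waves, \emph{Arch. Ration. Mech. Anal.} 152 (2000), 241--271.

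\bibitem{CS} X. Cabr\'e and J. Sol\`a-Morales, Layer solutions in a half-space for boundary reactions, \emph{Comm. Pure Appl. Math.} 58 (2005), 1678--1732.

\bibitem{CH} M. Cadiot and S. Haziot, Global bifurcation and the constructive existence of overhanging periodic steady water waves, arXiv:2607.13567.

\bibitem{CSV} A. Constantin, W. Strauss and E. V\u arv\u aruc\u a, Global bifurcation of steady gravity water waves with critical layers, \emph{Acta Math.} 217 (2016), 195--262.

\bibitem{CR} M. G. Crandall and P. H. Rabinowitz, Bifurcation from simple eigenvalues, \emph{J. Funct. Anal.} 8 (1971), 321--340.

\bibitem{FLS} R. L. Frank, E. Lenzmann and L. Silvestre, Uniqueness of radial solutions for the fractional Laplacian, \emph{Comm. Pure Appl. Math.} 69 (2016), 1671--1726.

\bibitem{H} S. V. Haziot, V. M. Hur, W. Strauss, J. F. Toland, E. Wahl\'en, S. Walsh and M. H. Wheeler, Traveling water waves---the ebb and flow of two centuries, \emph{Quart. Appl. Math.} 80 (2022), 317--401.

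\bibitem{KN} G. Keady and J. Norbury, On the existence theory for irrotational water waves, \emph{Math. Proc. Cambridge Philos. Soc.} 83 (1978), 137--157.

\bibitem{K1} K. Kobayashi, Numerical verification of the global uniqueness of a positive solution for Nekrasov's equation, \emph{Japan J. Indust. Appl. Math.} 21 (2004), 181--218.

\bibitem{K2} K. Kobayashi, On the global uniqueness of Stokes' wave of extreme form, \emph{IMA J. Appl. Math.} 75 (2010), 647--675.

\bibitem{LH1} M. S. Longuet-Higgins, Integral properties of periodic gravity waves of finite amplitude, \emph{Proc. Roy. Soc. London A} 342 (1975), 157--174.

\bibitem{LH2} M. S. Longuet-Higgins, Some new relations between Stokes's coefficients in the theory of gravity waves, \emph{J. Inst. Math. Appl.} 22 (1978), 261--273.

\bibitem{LHF} M. S. Longuet-Higgins and M. J. H. Fox, Theory of the almost-highest wave. Part 2, \emph{J. Fluid Mech.} 85 (1978), 769--786.

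\bibitem{P1} P. I. Plotnikov, A proof of the Stokes conjecture in the theory of surface waves, \emph{Stud. Appl. Math.} 108 (2002), 217--244 (Russian original 1982).

\bibitem{P2} P. I. Plotnikov, Nonuniqueness of solutions of the problem of solitary waves and bifurcation of critical points of smooth functionals, \emph{Math. USSR-Izv.} 38 (1992), 333--357.

\bibitem{PT1} P. I. Plotnikov and J. F. Toland, The Fourier coefficients of Stokes' waves, in \emph{Nonlinear Problems in Mathematical Physics and Related Topics I}, Kluwer/Plenum, 2002, 303--315.

\bibitem{PT2} P. I. Plotnikov and J. F. Toland, Convexity of Stokes waves of extreme form, \emph{Arch. Ration. Mech. Anal.} 171 (2004), 349--416.

\bibitem{SSV} R. L. Schilling, R. Song and Z. Vondra\v cek, \emph{Bernstein Functions}, 2nd ed., De Gruyter, 2012.

\bibitem{SS} J. A. Simmen and P. G. Saffman, Steady deep-water waves on a linear shear current, \emph{Stud. Appl. Math.} 73 (1985), 35--57.

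\bibitem{T1} J. F. Toland, On the existence of a wave of greatest height and Stokes's conjecture, \emph{Proc. Roy. Soc. London A} 363 (1978), 469--485.

\bibitem{T2} J. F. Toland, Stokes waves, \emph{Topol. Methods Nonlinear Anal.} 7 (1996), 1--48.

\end{thebibliography}

\end{document}
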